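\documentclass[12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{examples*}{Examples}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathfrak H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\bu}{\mathbf u}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
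\title{The maximum of a modular form with primitive nebentypus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the sup-norm of every weight two newform $f$ of square level $N$ and primitive nebentypus:
$\|f\|_\infty\sim(2\pi e)^{-1}N^{1/4}\max_n|a_n|n^{-1/2}$.
A corresponding formula, with error $o(N^{1/4})$, holds at every level. It follows that for primitive nebentypus the best constant in Templier's lower bound $\|f\|_\infty\gg N^{1/4}$ is $\sqrt3/(2\pi e)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\chi$ be an even \emph{primitive} Dirichlet character modulo $N$. We denote by $S_2^*(N,\chi)$ the set of newforms of weight two, level $N$ and nebentypus $\chi$, written as
\[
f(z)=y\sum_{n\ge1}a_nn^{1/2}e^{2\pi inz},\qquad a_1=1,\quad z=x+iy\in\HH .
\]
Thus $|f|$ is a bounded function on $\Gamma_0(N)\backslash\HH$, and Deligne's bound is $|a_n|\le\tau(n)$. Throughout, $q$ is the largest integer with $q^2\mid N$.

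Templier \cite{Te} proved the first of the inequalities
\begin{equation}\label{known}
(2\pi e)^{-1}q^{1/2}\le\|f\|_\infty\ll_\epsilon N^{\epsilon}(N/q)^{1/2},
\end{equation}
which gives $\|f\|_\infty\gg N^{1/4}$ for square $N$. The second is due to Comtat \cite{Co}. Saha \cite{Sa1} and Assing \cite{As} extended the lower bound to other types of ramification. For square-free $N$ one has $\|f\|_\infty\ll N^{1/3+\epsilon}$, see \cite{HT,Sa2}. When the level is square-free and the character is trivial, Khayutin, Nelson and Steiner \cite{KNS} obtained $N^{1/4+\epsilon}$.

\subsection{Main result}
For square $N$, the bounds \eqref{known} settle the exponent but not the order of magnitude. Templier's large values come from one Fourier coefficient at one cusp. The question is whether $f$ can be larger elsewhere. We show that asymptotically it cannot, once the right coefficient is chosen. Put
\[
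h_f:=\max_{n\ge1}\frac{|a_n|}{\sqrt n},\qquad
Z:=\exp\Bigl(\frac{\log N}{(\log\log N)^3}\Bigr).
\]
We have $1\le h_f\le\tau(12)/\sqrt{12}=\sqrt3$. The number $h_f$ depends only on the Euler factors at $2$ and $3$.

\begin{theorem}\label{th:main}
For all $N\ge16$, all even primitive $\chi$ modulo $N$ and all $f\in S_2^*(N,\chi)$,
\[
\|f\|_\infty=\frac{h_f}{2\pi e}\,q^{1/2}+O\bigl(N^{1/4}Z^{-1}\bigr).
\]
The implied constant is absolute.
\end{theorem}

\begin{corollary}\label{cor:const}
As $N\to\infty$, with $\chi$ primitive and $f\in S_2^*(N,\chi)$, the accumulation points of $2\pi e\,N^{-1/4}\|f\|_\infty$ form the interval $[0,\sqrt3]$. Along square levels they form the interval $[1,\sqrt3]$. In particular
\[
\limsup_{N\to\infty}\ \max_{\chi,f}\frac{\|f\|_\infty}{N^{1/4}}=\frac{\sqrt3}{2\pi e}.
\]
\end{corollary}

\begin{examples*}
\begin{enumerate}[(i)]
\item If $N$ is a square, then $\|f\|_\infty\sim(2\pi e)^{-1}h_fN^{1/4}$.
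\item If $N$ is square-free, then $\|f\|_\infty\ll N^{1/4}/Z$. This saves more than any power of $\log N$ over $N^{1/4}$.
\end{enumerate}
\end{examples*}

\begin{remarks*}
\begin{enumerate}[(i)]
\item In the notation of \cite[\S3]{Te} the main term is $(2\pi e)^{-1}\prod_ph(\pi_p)$. The unramified factors are taken there to be $1$. This is correct for $p\ge5$, while the factors at $2$ and $3$ produce $h_f$.
\item We do not prove a power saving, and we do not treat imprimitive characters. The cancellation below comes from $\chi$, so the trivial character would need a different argument.
\end{enumerate}
\end{remarks*}

\subsection{Away from the cusps}
For $\fa\in\PP^1(\Q)$ choose $\sigma_\fa\in\SL_2(\Z)$ with $\sigma_\fa\infty=\fa$. Let $w_\fa$ be the width of $\fa$ for $\Gamma_0(N)$, and put $y_\fa(z):=\operatorname{Im}(\sigma_\fa^{-1}z)/w_\fa$. The Fourier expansion at $\fa$ has about $1/y_\fa(z)$ significant terms. It controls $f(z)$ well enough if this number is at most
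\[
J:=N^{1/2}Z^{-3}.
\]
Most of the paper concerns the remaining points.

\begin{theorem}\label{th:bulk}
Let $f$ be as in Theorem~\ref{th:main}. If $y_\fa(z)\le1/J$ for all $\fa\in\PP^1(\Q)$, then $f(z)\ll N^{1/4}/Z$.
\end{theorem}

\subsection{Ideas of proof}
We first express $|f(z)|^2$ as a sum of Hecke eigenvalues over about $N$ integer matrices. Formulas of this kind are due to Nelson \cite{Ne}, who treats square-free level and trivial character. We then amplify and apply Cauchy's inequality. This leads to pairs of matrices with equal determinant, as in the amplified fourth moment of Duke, Friedlander and Iwaniec \cite{DFI} and in \cite{KNS}. Counting such pairs cannot go below $N^{1/4}$, so cancellation is needed.

The sum over pairs has the form $\sum_t\chi(t)F(\cL_t)$. Here $t$ runs over $\PP^1(\Z/N\Z)$ and $\cL_t$ is a unimodular lattice of rank eight. A rational torus acts on these lattices, and it moves $t$ by M\"obius maps $\gamma_\ell$. Let $\ell$ run over the divisors of a product $P$ of $k$ small primes. Then the vector $(F(\cL_{\gamma_\ell t}))_\ell$ has $2^k$ coordinates but, up to a small error, only $P^{O(1)}$ possible values. The $2^k$ functions $\chi(\gamma_\ell t)$, on the other hand, are nearly independent. A high moment and a union bound give the cancellation.

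This step is modelled on the proof that Chowla's conjecture implies Sarnak's \cite{Sar,Tao}; see \cite{ESS} for analogues with Kloosterman sums. Averaging over a torus to bound twisted periods is an idea of Venkatesh \cite{Ve}.

The argument fails for lattices with a very short vector. We classify these and show that the amplifier disposes of them. In the counting we separate pairs of equal and unequal trace, following \cite{KNS}.

\section{Complements to the main results}

\subsection{The distribution of the sup-norm}
Let $U_j(2\cos\theta)=\sin((j+1)\theta)/\sin\theta$, and put
\[
h(x_2,x_3):=\prod_{p=2,3}\max_{j\ge0}p^{-j/2}|U_j(x_p)|,\qquad x_2,x_3\in[-2,2].
\]

\begin{proposition}\label{prop:dist}
Let $N\to\infty$ through integers prime to $6$ with $N/q^2$ fixed. Give $f\in S_2^*(N,\chi)$ a probability proportional to the inverse square of its Petersson norm. Then $2\pi e\,q^{-1/2}\|f\|_\infty$ converges in law to $h(x_2,x_3)$, where $x_2,x_3$ are independent and Sato--Tate distributed.
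\end{proposition}

We have $h(x_2,x_3)=1$ exactly when $|x_2|\le\sqrt2$ and $|x_3|\le\sqrt3$. So the constant $(2\pi e)^{-1}$ of \cite{Te} is asymptotically exact with probability
$(\frac12+\frac1\pi)(\frac23+\frac{\sqrt3}{2\pi})=0.77\ldots$

\subsection{A point where the maximum is nearly attained}
\begin{proposition}\label{prop:point}
Let $N=q^2$ with $q\ge96$. Let $b$ be the least integer with $|a_b|=h_f\sqrt b$, and choose $a\in\Z$ with $\chi(1+aq)=e^{2\pi ib/q}$. Then
\[
\Bigl|f\Bigl(\frac aq+\frac{2\pi ib}{q^3}\Bigr)\Bigr|=\bigl(1+O(Z^{-1})\bigr)\|f\|_\infty .
\]
\end{proposition}

Both propositions are proved in Section~\ref{sec:other}. From now on $N$ is sufficiently large.

\section{Whittaker expansions at the cusps}

Let $\varphi$ be the lift of $f$ to $\SL_2(\R)$. Thus $\varphi(g_z)=f(z)$ for $g_z=y^{-1/2}\mat yx01$, and $\varphi(\gamma g)=\chi(d)\varphi(g)$ for $\gamma=\mat abcd\in\Gamma_0(N)$. Let $\pi$ be the associated automorphic representation. Put
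\[
R:=\mat{\Z}{\Z}{N\Z}{\Z},\qquad v_\fa:=\sigma_\fa\mat0{w_\fa}00\sigma_\fa^{-1}.
\]
The nilpotent elements of $R$ are the integer multiples of the $v_\fa$. For the Frobenius norm $|\cdot|$ we have
\begin{equation}\label{nilnorm}
|g_z^{-1}v_\fa g_z|=1/y_\fa(z).
\end{equation}
Let $c_\fa$ be the greatest common divisor of $N$ and the denominator of $\fa$, and let $q_\fa:=(c_\fa,N/c_\fa)$. Then $q_\fa\mid q$ and $w_\fa=N/(c_\fa q_\fa)$. Write $\kappa(y):=ye^{-2\pi y}$, whose maximum is $(2\pi e)^{-1}$.

\subsection{The expansion}
The local formulas in the next proof are known \cite{Te,As,Co}. We recall the computation.

\begin{lemma}\label{lem:wh}
There is an integer $1\le b_\fa\le q_\fa$ such that for all $z\in\HH$ and $x\in\R$,
\[
\varphi\bigl((1+xv_\fa)g_z\bigr)=q_\fa^{1/2}\sum_{\substack{n\ge1\\ n\equiv b_\fa\ (q_\fa)}}\varepsilon_n\frac{|a_n|}{\sqrt n}\,\kappa\Bigl(\frac{ny_\fa(z)}{q_\fa}\Bigr)e^{2\pi inx/q_\fa},
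\]
where the $\varepsilon_n$ have modulus one and do not depend on $x$. Moreover $\|f\|_\infty\ge(2\pi e)^{-1}h_fq^{1/2}$.
\end{lemma}

\begin{proof}
Let $W_p$ be the Whittaker newvector of $\pi_p$, with $W_p(1)=1$, for an unramified additive character $\psi$. Suppose $p^c\|N$ with $c\ge1$. Then $\pi_p$ is an unramified twist of $1\boxplus\eta$, with $\eta$ unitary of conductor $p^c$, and $|a_p|=1$ \cite[\S3]{Te}. For $0\le i\le c$ put $W^{(i)}(y):=|W_p(\mat y001\mat10{p^i}1)|$.

For $i=c$, and by the Atkin--Lehner involution for $i=0$, we have $W^{(i)}(y)=|p^{c-i}y|^{1/2}$ if $p^{c-i}y\in\Z_p$, and $W^{(i)}(y)=0$ otherwise. For $0<i<c$ the Jacquet integral gives, as in \cite[\S4]{Te},
\[
W^{(i)}(y)=p^{c/2}|y|^{1/2}\Bigl|\int_{1+p^{c-i}\Z_p}\eta(u)\psi(p^{-i}yu)\,du\Bigr|.
\]
The integral vanishes unless $p^{c-i}y$ is a unit. In that case its squared modulus is $p^{i-c}\int\eta(1+u)\psi(p^{-i}yu)\,du$, taken over $p^{\max(i,c-i)}\Z_p$, where the integrand is a character. Hence $W^{(i)}(y)=p^{\min(i,c-i)/2}$ if $p^{c-i}y$ lies in a certain unit class modulo $p^{\min(i,c-i)}$, and $W^{(i)}(y)=0$ otherwise.

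The Whittaker expansion at $\fa$ involves the indices $i=v_p(c_\fa)$, and its frequencies are $nc_\fa/N$. This gives the formula. We also see that $\prod_p\max|W_p|=h_fq^{1/2}$. The global Whittaker function is an average of values of the form against a character, so it is bounded by $\|f\|_\infty$. This is Templier's argument, and it gives the last assertion.
\end{proof}

All terms after the first will be estimated by
\begin{equation}\label{tail}
q_\fa^{1/2}\sum_{\substack{n>q_\fa\\ n\equiv b_\fa\ (q_\fa)}}\frac{\tau(n)}{\sqrt n}\Bigl(1+\frac n{q_\fa J}\Bigr)^{-2}\ll J^{1/2}\log N\ll N^{1/4}/Z .
\end{equation}
To prove this, split into ranges $n\asymp q_\fa X$. For $X\le N^{1/4}$ use $\tau(n)\ll N^\epsilon$. For larger $X$ use Shiu's theorem \cite{Sh}, by which $\tau(n)$ has mean $O(\log x)$ over $n\le x$ in a reduced class of modulus at most $x^{2/3}$.

\subsection{Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:bulk}}
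The lower bound is in Lemma~\ref{lem:wh}. If $y_\fa(z)\ge1/J$ for some $\fa$, then that lemma and \eqref{tail} give
\begin{equation}\label{oneterm}
|f(z)|=q_\fa^{1/2}\frac{|a_{b_\fa}|}{\sqrt{b_\fa}}\,\kappa\Bigl(\frac{b_\fa y_\fa(z)}{q_\fa}\Bigr)+O(N^{1/4}/Z).
\end{equation}
The first term is at most $(2\pi e)^{-1}h_fq^{1/2}$. All other points are covered by Theorem~\ref{th:bulk}. \qed

\section{A reproducing formula and amplification}

\subsection{The formula}
For a real matrix $\alpha=\mat abcd$ we write $a(\alpha),d(\alpha)$ for the diagonal entries, and $\bu(\alpha):=\frac12(a+d+i(c-b))$. Then $4|\bu(\alpha)|^2=|\alpha|^2+2\det\alpha\ge4\det\alpha$. Define
\[
V(x):=\frac1{2\pi i}\int_{(3)}(2s-1)\zeta(2s)\Gamma(s)\Gamma(s+2)(4\pi^2x)^{-s}ds.
\]
Shifting the contour shows that $V(x)$ and $xV'(x)$ are $O(e^{-\sqrt x})$ for $x>0$. Put
\[
\Phi_0(\alpha):=\frac{\det\alpha}{\bu(\alpha)^2}\,V\Bigl(\frac{|\bu(\alpha)|^2}N\Bigr)\quad\text{if }\det\alpha>0,\qquad\Phi_0(\alpha):=0\quad\text{otherwise.}
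\]

Let $(m,N)=1$ and let $\alpha\in m^{-1}R$ have determinant $n\in\Z_{>0}$. The entries $a,d$ make sense modulo $N$, and $ad\equiv n$. If $(a,d,N)>1$, put $c_f(\alpha):=0$. Otherwise write $n=n_1n_2$, where $n_2$ is the part of $n$ supported on the primes dividing $(a,N)$. With $\chi=\prod_{p\mid N}\chi_p$, put
\[
c_f(\alpha):=\overline{a_{n_1}}\,a_{n_2}\,\tilde\chi(\alpha),\qquad
\tilde\chi(\alpha):=\prod_{p\mid N,\ p\nmid n_2}\chi_p(a/n_2)\prod_{p\mid n_2}\chi_p(n_1/d).
\]

\begin{proposition}\label{prop:formula}
There is an absolute constant $C_0$ such that for $(m,N)=1$ and $g_1,g_2\in\SL_2(\R)$,
\[
\bar\chi(m)a_{m^2}\,\varphi(g_1)\overline{\varphi(g_2)}
=C_0\sum_{\delta\mid m^2}\frac\delta m\sum_{\substack{\alpha\in\frac\delta mR\\ \det\alpha\in\delta\Z_{>0}}}\frac{c_f(\alpha)}{\sqrt{\det\alpha}}\,\Phi_0(g_2^{-1}\alpha g_1).
\]
\end{proposition}

\begin{proof}
We use the spectral decomposition in weight two and nebentypus $\chi$, see \cite{DFI}. The Hecke operator $T_n$ is $n^{-1/2}$ times the correspondence given by the $\alpha\in R$ with $\det\alpha=n$, weighted by $\chi(a)$. Its adjoint has weight $\bar\chi(d)$. Since $\chi$ is primitive, there are no oldforms. Each cuspidal or Eisenstein representation $\pi'$ in the spectrum contributes one vector $\varphi'$, on which $T_n$ and $T_n^*$ act by $\lambda'(n)$ and $\overline{\lambda'(n)}$. Let $r$ be its spectral parameter, with $ir=1/2$ in the holomorphic case.

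For $p^c\|N$, both $\pi_p$ and $\pi'_p$ are induced from one unramified and one ramified unitary character, and they have the same central character. So the parameter of $\tilde\pi_p\times\pi'_p$ is $\xi\oplus\xi^{-1}\oplus\eta\oplus\eta^{-1}$. Here $\xi$ is unramified with $\xi(p)=\overline{a_p}\lambda'(p)$, and $\eta$ has conductor $p^c$ with $\eta(-1)=\chi_p(-1)$. Comparing Euler factors gives
\begin{equation}\label{RS}
L(s,\tilde\pi\times\pi')=\zeta(2s)\sum_{\substack{(n_1,n_2)=1\\ n_2\mid N^\infty}}\frac{\overline{a_{n_1}}a_{n_2}\lambda'(n_1)\overline{\lambda'(n_2)}}{(n_1n_2)^s}.
\end{equation}
This $L$-function is self-dual of conductor $N^2$. Its local root number is $\chi_p(-1)$ at $p\mid N$ and $1$ at all other places, including infinity. By Rankin--Selberg theory \cite{Ja},
\[
\Lambda(s,\pi'):=N^s(2\pi)^{-2s}\Gamma(s+\tfrac12+ir)\Gamma(s+\tfrac12-ir)L(s,\tilde\pi\times\pi')
\]
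is therefore invariant under $s\mapsto1-s$. It is entire, except for simple poles at $0$ and $1$ when $\pi'=\pi$. Moving the contour to $\operatorname{Re}s=-2$, we find
\begin{equation}\label{detect}
\frac1{2\pi i}\int_{(3)}(2s-1)\Lambda(s,\pi')\,ds=\operatorname*{Res}_{s=1}\Lambda(s,\pi').
\end{equation}
We have $\sum|a_n|^2n^{-s}=L(s,\tilde\pi\times\pi)\zeta(2s)^{-1}\prod_{p\mid N}(1+p^{-s})^{-1}$, and $\Gamma_0(N)$ has index $N\prod_{p\mid N}(1+1/p)$. By Rankin's formula, the residue for $\pi'=\pi$ is thus a non-zero absolute constant times $\int_{\Gamma_0(N)\backslash\HH}|f|^2y^{-2}dx\,dy$.

The kernel $k_s(g_2^{-1}g_1)$, with $k_s:=\bu^{-2}|\bu|^{-2s}$, acts on $\varphi'$ by the scalar
\[
\int_\HH\frac{(4y)^{1+s}\,y^{1/2+ir}}{(1+y+ix)^{s+2}(1+y-ix)^s}\frac{dx\,dy}{y^2}
=4\pi\frac{\Gamma(s+\frac12+ir)\Gamma(s+\frac12-ir)}{\Gamma(s)\Gamma(s+2)},
\]
by two beta integrals. The correspondence $\sqrt{n_1n_2}\,T_{n_1}T_{n_2}^*$ consists of the $\alpha\in R$ with $(a,d,N)=1$ that give rise to the factorization $n_1n_2$, with weight $\tilde\chi(\alpha)$. Apply the combination of these operators given by \eqref{RS} to the pre-trace formula for $k_s$. The spectral sum and integral of $\Lambda(s,\pi')\varphi'(g_1)\overline{\varphi'(g_2)}$, with $\varphi'$ normalized, is then an absolute constant times
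\[
N^s(2\pi)^{-2s}\Gamma(s)\Gamma(s+2)\zeta(2s)\sum_{\alpha\in R,\ \det\alpha>0}c_f(\alpha)\sqrt{\det\alpha}\;k_s(g_2^{-1}\alpha g_1).
\]
Multiply by $2s-1$ and integrate over $\operatorname{Re}s=3$. Everything converges absolutely, because of the gamma factors. By \eqref{detect} only $\pi$ survives, which proves the case $m=1$.

For general $m$ apply $T_{m^2}$ in the variable $g_1$, and use $T_{m^2}T_{n_1}=\sum_{\delta\mid(m^2,n_1)}\chi(\delta)T_{m^2n_1/\delta^2}$. Then multiply the resulting matrices by $\delta/m$. This restores the determinant $n_1n_2$ and multiplies $\tilde\chi$ by $\chi(\delta/m)$.
\end{proof}

\subsection{The geometry at the point $z$}\label{sec:geom}
Fix $z$ as in Theorem~\ref{th:bulk}. On $M_2(\R)$ we use the length and the bilinear form
\[
\|\alpha\|:=N^{-1/2}|g_z^{-1}\alpha g_z|,\qquad B(\alpha,\beta):=\det(\alpha+\beta)-\det\alpha-\det\beta .
\]
Orthogonality and isotropy always refer to $B$. For a lattice $\Lambda$, we write $\Lambda(\mu)$ for its set of vectors of length at most $\mu$, and $\lambda_i(\Lambda)$ for its successive minima. Recall that $\#\Lambda(\mu)\asymp\prod_i(1+\mu/\lambda_i)$.

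The form $B/N$ differs from the Euclidean inner product by an isometry. So $|B(\alpha,\beta)|\le N\|\alpha\|\|\beta\|$, and the minima of dual lattices are reciprocal up to constants. By \eqref{nilnorm},
\begin{equation}\label{nil}
\|v\|\ge Z^{-3}\quad\text{for all non-zero nilpotent }v\in R .
\end{equation}

The dual of $R$ under $B/N$ is $R^\sharp:=\{\alpha\in R:N\mid a,\ N\mid d\}$, of covolume $\asymp N$. The trace and determinant are integers on $R$ and multiples of $N$ on $R^\sharp$. Hence \eqref{nil} gives $\lambda_1(R)\gg N^{-1/2}$ and $\lambda_1(R^\sharp)\ge Z^{-3}$. It follows that $\lambda_4(R^\sharp)\ll N^{1/2}$ and $\lambda_3(R^\sharp)\gg N^{1/6}$.

Put $A:=\log\log\log N$. We may therefore choose $Y\in\{Z,Z^{A^2},Z^{A^4}\}$ such that, with
\[
L:=Y^A,
\]
no minimum of $R^\sharp$ lies in $(Y,L^A]$. We write $X\preceq X'$ if $X\ll_\epsilon L^\epsilon X'$ for every $\epsilon>0$. Thus $Y,Z,\log N\preceq1$, while $L^A$ exceeds every fixed power of $L$. For fixed $0<\epsilon<1$,
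\begin{equation}\label{rankin}
\sum_{g\mid N}g^{-\epsilon}\le\exp\bigl(O_\epsilon((\log N)^{1-\epsilon})\bigr)\preceq1 .
\end{equation}
In particular $N$ has $\preceq X^\epsilon$ divisors up to $X$.

Let $U$ be the rational span of $R^\sharp(Y)$. It consists of traceless matrices. Put
\[
E:=U^\perp,\qquad\nu:=\dim E\in\{2,3,4\}.
\]
By the choice of $Y$ and by duality:
\begin{equation}\label{gap}
\begin{gathered}
R^\sharp(L^A)\subset U,\qquad R(L^{-1/3})\subset E,\\
R\cap E\text{ contains $\nu$ independent vectors of length }\ll L^{-A}.
\end{gathered}
\end{equation}
The elements of $E\cap U$ are nilpotent. If $\nu=2$, then $E=\Q+\Q v$ with $v\in R$ traceless and very short. By \eqref{nil} we have $\det v\ne0$, so $E$ is a quadratic \'etale algebra and $E\cap U=0$.

\subsection{Removing the triangular matrices}
The space $U$ contains at most two rational isotropic lines. Call them $\Q v_i$, where $v_i$ is one of the $v_\fa$; for a missing line put $v_i=0$. The form $\det/N$ on $U\cap R^\sharp$ has coefficients $O(Y^2)$ in a reduced basis. So each line contains a non-zero $v_i^\sharp\in R^\sharp$ with $\|v_i^\sharp\|\preceq1$. By \eqref{nil}, $\Z v_i^\sharp$ has index $\preceq1$ in $\Z v_i$. For $v_i\neq0$ the hyperplane $v_i^\perp$ is the algebra of matrices fixing the corresponding cusp. We call its elements \emph{triangular}.

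Fix a smooth $\phi$ supported in $[-1,1]$ with integral one. Let $\omega$ be the Dirac mass at $0$ minus $J\phi(Jx)\,dx$. In Proposition~\ref{prop:formula} take $m\le4L^2$ and $g_i=(1+x_iv_i)g_z$. For each $i$ with $v_i\ne0$, integrate against $d\omega(x_i)$. By Lemma~\ref{lem:wh} and \eqref{tail}, this replaces $\varphi(g_i)$ by a number
\begin{equation}\label{phii}
\varphi_i=f(z)+O(N^{1/4}/Z).
\end{equation}
Indeed the term $n=b_\fa$ is $O(\tau(b_\fa)/J)$, because $y_\fa(z)\le1/J$.

On the support of $\omega$ we have $|g_z^{-1}g_i|\preceq1$. We may truncate $V$ smoothly at $(\log N)^3$, at a cost of $O(1)$. Let $\Phi_1(\alpha)$ be the resulting integral of $\Phi_0(g_2^{-1}\alpha g_1)$.

Let $\alpha\in v_i^\perp$ have determinant $n>0$. The line $\alpha+\R v_i$ equals both $\alpha(1+\R v_i)$ and $(1+\R v_i)\alpha$. As $\omega$ has total mass zero, $\Phi_1$ has integral zero on this line. Its total variation there is $O(1)$: along the line $\bu$ is affine with $|\bu|^2\ge n$, and the gradient of $\Phi_0$ in $\bu$ is $O(n|\bu|^{-3})$. So the sum of $\Phi_1$ over $\alpha+\frac\delta m\Z v_i^\sharp$ is $O(1)$. The function $c_f$ is constant on this progression.

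The eigenvalues of $\alpha$ lie in $m^{-1}\Z$, so there are $\preceq\tau(n)$ such progressions for each $n$. If there are two lines, then $v_1^\perp\cap v_2^\perp$ likewise contains $\preceq\tau(n)$ of our matrices of determinant $n$. Hence the triangular matrices contribute
\[
\preceq\sum_{\delta\mid m^2}\frac\delta m\sum_{\delta\mid n,\ n\preceq N}\frac{\tau(n)^2}{\sqrt n}\preceq\frac{\sqrt N}m .
\]
Put $\Phi(\alpha):=\Phi_1(\alpha)\prod_{v_i\ne0}\min(1,4L^2|B(\alpha,v_i^\sharp)|/N)$. On $m^{-1}R$ this exactly removes the triangular matrices. We have shown that
\begin{equation}\label{start}
\bar\chi(m)a_{m^2}\varphi_1\overline{\varphi_2}-C_0\sum_{\delta\mid m^2}\frac\delta m\sum_{\substack{\alpha\in\frac\delta mR\\ \det\alpha\in\delta\Z_{>0}}}\frac{c_f(\alpha)\Phi(\alpha)}{\sqrt{\det\alpha}}\preceq\frac{\sqrt N}m .
\end{equation}
The function $\Phi$ vanishes unless $\det\alpha>0$, $\alpha$ is not triangular, and $\|\alpha\|\le\rho$, for some $1\le\rho\preceq1$. It is locally Lipschitz away from $0$, and
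\begin{equation}\label{Phi}
\Phi(\alpha)\preceq\frac{|\det\alpha|}{N\|\alpha\|^2}\le1,\qquad\|\nabla\Phi(\alpha)\|\preceq\frac{L^2}{\|\alpha\|}.
\end{equation}

\subsection{The lattices $\cL_t$}
To a pair of matrices we attach
\[
X(\alpha,\beta):=\begin{pmatrix}a(\alpha)&d(\beta)\\ a(\beta)&d(\alpha)\end{pmatrix}.
\]
We view $t\in\PP^1(\Z/N\Z)$ as a line in $(\Z/N\Z)^2$. For $m,m'$ prime to $N$, let $\cL_t^{m,m'}$ be the lattice of $(\alpha,\beta)\in m^{-1}R\oplus m'^{-1}R$ such that both columns of $X(\alpha,\beta)$ lie in $t$. Put $\cL_t:=\cL_t^{1,1}$, so that $\cL_t\subset\cL_t^{m,m'}\subset(mm')^{-1}\cL_t$.

The lattice $\cL_t$ has index $N^2$ in $R^2$, and the quadratic form $(\det\alpha-\det\beta)/N$ is integral on it. Hence $\cL_t$ is self-dual for this form, and its minima satisfy $\lambda_i\lambda_{9-i}\asymp1$.

Put $\chi(t_1:t_2):=\chi(t_1)\bar\chi(t_2)$. This is supported on the points $(t:1)$ with $t\in(\Z/N\Z)^\times$, which we call units. For a unit $t$ the congruences read
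\begin{equation}\label{cong}
a(\alpha)\equiv t\,a(\beta),\qquad d(\beta)\equiv t\,d(\alpha)\pmod N .
\end{equation}
A given pair satisfies \eqref{cong} for at most $(a(\alpha),d(\alpha),N)$ units $t$.

Let $\Psi$ be a finitely supported function on the matrices for which $c_f$ is defined. Put
\[
\cN(\Psi)^2:=\sum_{n_1,n_2}\Bigl|\sum_\alpha\tilde\chi(\alpha)\Psi(\alpha)\Bigr|^2,
\]
where the inner sum is over the $\alpha$ with $(a,d,N)=1$ that give rise to $(n_1,n_2)$. Two such matrices satisfy \eqref{cong} for exactly one unit $t$, and then $\tilde\chi(\alpha)=\chi(t)\tilde\chi(\beta)$. Conversely, \eqref{cong} and $\det\alpha=\det\beta$ force the same $(n_1,n_2)$. If a prime $p$ divides $(a,d,N)$, then \eqref{cong} depends only on $t$ modulo $N/p$, so the primitive character $\chi$ sums to zero over its solutions. Therefore
\begin{equation}\label{open}
\cN(\Psi)^2=\sum_t\chi(t)\sum_{\substack{\det\alpha=\det\beta\\ \eqref{cong}}}\Psi(\alpha)\overline{\Psi(\beta)}.
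\end{equation}

We are thus led to the sums
\[
S_t(m,m'):=\sum_{\substack{(\alpha,\beta)\in\cL_t^{m,m'}\\ \det\alpha=\det\beta\in\Z}}\Phi(\alpha)\overline{\Phi(\beta)}.
\]
From now on $m$ and $m'$ are of the form $1$, $p$ or $p^2$, with $p\in[L,2L]$ a prime not dividing $N$. Put $H:=L^{10^6}$. Fix a Lipschitz function $\psi:\R\to[0,1]$ with $\psi(x)=0$ for $x\le1$ and $\psi(x)=1$ for $x\ge2$. We call a unit $t$ \emph{high} if $\lambda_1(\cL_t)\le2/H$. The next two results are proved in Sections~\ref{sec:low} and~\ref{sec:high}.

\begin{proposition}\label{prop:low}
We have $\sum_t\chi(t)\,\psi\bigl(H\lambda_1(\cL_t)\bigr)S_t(m,m')\ll N/L$.
\end{proposition}

\begin{proposition}\label{prop:high}
There are weights $w_t\ge0$ with $\sum_tw_t\preceq N$, integers $1\le n_t\le N$, and a set of $\preceq1$ exceptional primes, with the following property. If $m,m'$ have no exceptional prime factor, then
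\begin{align*}
\sum_{t\ \mathrm{high}}|S_t(m,m)|&\preceq Nm^2,\\
\sum_{t\ \mathrm{high}}|S_t(m,m')|&\preceq N+\sum_tw_t\,(m,n_t)(m',n_t)\qquad\text{if }(m,m')=1 .
\end{align*}
\end{proposition}

\subsection{Proof of Theorem~\ref{th:bulk}}
For $p\nmid N$, the real numbers $x=\bar\chi(p)a_{p^2}$ and $x'=\bar\chi(p^2)a_{p^4}$ satisfy $x^2=x'+x+1$. So one of them has modulus at least $1/3$. Hence there are $j\in\{1,2\}$ and a set $\cM$ of $\gg L/\log L$ numbers $m=p^j$, with $p$ not exceptional, such that $|a_{m^2}|\ge1/3$.

Suppose $\Psi$ is supported on $\|\alpha\|\le\rho$. Cauchy's inequality and Deligne's bound give, for $\delta\le L^5$,
\begin{equation}\label{cauchy}
\Bigl|\sum_{\det\alpha\in\delta\Z_{>0}}\frac{c_f(\alpha)\Psi(\alpha)}{\sqrt{\det\alpha}}\Bigr|^2\le\cN(\Psi)^2\sum_{\delta\mid n,\ n\le N\rho^2}\frac{\tau(n)^3}n\preceq\frac{\cN(\Psi)^2}\delta .
\end{equation}

We claim that $\cN(1_{\frac\delta mR}\Phi)^2\preceq N(m/\delta)^2$ for $\delta\mid m^2$. For $\delta\le m$ this follows from \eqref{open} and the two propositions. For $\delta>m$, divide the matrices in \eqref{open} by $\delta/m$ and apply Lemma~\ref{lem:short} below with $\mu=2\rho m/\delta$. Since $\delta>1$ implies $\delta\ge L$, the terms $\delta>1$ in \eqref{start} are $\preceq(N/L)^{1/2}$.

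Choose $x_m$ of modulus one with $x_m\bar\chi(m)a_{m^2}>0$, and put $\Psi:=\sum_{m\in\cM}x_mm^{-1}1_{m^{-1}R}\Phi$. Summing \eqref{start} over $m$ and using \eqref{cauchy}, we get
\[
|\cM|\,|\varphi_1\varphi_2|\preceq|\cM|(N/L)^{1/2}+\cN(\Psi).
\]
For $1\le n\le N$ we have $\sum_{m\in\cM}(m,n)/m\ll\log N$. So \eqref{open} and the two propositions give
\[
\cN(\Psi)^2=\sum_{m,m'\in\cM}\frac{x_m\overline{x_{m'}}}{mm'}\sum_t\chi(t)S_t(m,m')\preceq N|\cM| .
\]
Thus $|\varphi_1\varphi_2|\preceq(N/L)^{1/2}$. One of the $\varphi_i$ is then $O(N^{1/4}L^{-1/5})$, and the theorem follows from \eqref{phii}. \qed

\section{Lattices without short vectors}\label{sec:low}

Put $F(t):=\psi(H\lambda_1(\cL_t))S_t(m,m')$ for $t\in\PP^1(\Z/N\Z)$. Counting lattice points gives $F(t)\ll L^{O(1)}$. Let
\[
k:=\bigl\lfloor\log N/(\log\log N)^{5/2}\bigr\rfloor,
\]
and let $P$ be the product of the first $k$ primes not dividing $2N$. These primes are at most $(\log N)^2$. So $2^k\le P\le(\log N)^{2k}$ and $(P,mm')=1$. Note also that $L=e^{o(k)}$. For $\ell\mid P$ put
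\[
\gamma_\ell:=\frac12\begin{pmatrix}\ell+1&\ell-1\\ \ell-1&\ell+1\end{pmatrix}.
\]
This is an integer matrix of determinant $\ell$, so it permutes $\PP^1(\Z/N\Z)$.

\subsection{The function $F$ has few patterns}
\begin{lemma}\label{lem:pattern}
There is an absolute constant $C\ge1$ and a partition of $\PP^1(\Z/N\Z)$ into at most $P^C$ classes, such that $|F(\gamma_\ell t)-F(\gamma_\ell t')|\le1/P$ for all $\ell\mid P$ whenever $t,t'$ are in the same class.
\end{lemma}

\begin{proof}
Let $D_\ell$ be the linear map on pairs $(\alpha,\beta)$ that fixes the off-diagonal entries and replaces $X=X(\alpha,\beta)$ by $\ell^{-1}\gamma_\ell X\gamma_\ell$. It preserves $\det X$, and hence $\det\alpha-\det\beta$. A direct computation shows that it fixes the traceless parts of $\alpha$ and $\beta$, and multiplies $\tr\alpha\pm\tr\beta$ by $\ell^{\pm1}$. So $D_\ell^{\pm1}$ has operator norm $\ell$, for every $z$. The maps $\ell D_\ell^{\pm1}$ preserve $R^2$. Comparing localizations, we get
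\begin{equation}\label{move}
\cL_{\gamma_\ell t}^{m,m'}=(m^{-1}R\oplus m'^{-1}R)\cap(\ell mm')^{-1}D_\ell\cL_t .
\end{equation}
The same holds with $m=m'=1$, and in particular $\ell D_\ell\cL_t\subset\cL_{\gamma_\ell t}$.

If $\lambda_1(\cL_t)\le1/(HP^2)$, then all $F(\gamma_\ell t)$ vanish. These $t$ form one class. For the other $t$, self-duality shows that $\cL_t$ has a basis $b_1,\dots,b_8$ of length $O(HP^2)$. Any vector of length $P^{O(1)}$ has coordinates $P^{O(1)}$ in this basis. We classify $t$ by the residues of the $b_i$ modulo $(Pmm')^2R^2$ and by their positions up to $P^{-C'}$, where $C'$ is a large constant. This gives $P^{O(1)}$ classes.

Let $t,t'$ be in the same class. The two Gram matrices are integral and close, so they are equal. By \eqref{move}, the vectors of $\cL_{\gamma_\ell t}$ and $\cL_{\gamma_\ell t'}$ are then indexed by the same sets of coordinates. So are the pairs in $S_{\gamma_\ell t}(m,m')$ and $S_{\gamma_\ell t'}(m,m')$. Corresponding non-zero vectors have length at least $P^{-O(1)}$, and those of length $P^{O(1)}$ differ by at most $\delta:=P^{O(1)-C'}$. In particular the two values of $\psi$ differ by $O(H\delta)$.

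It remains to compare the weights $\Phi(\alpha)\overline{\Phi(\beta)}$, of which there are $P^{O(1)}$. If $\|\alpha\|,\|\beta\|\ge\sqrt\delta$, they differ by at most $P^{O(1)}\sqrt\delta$, by the gradient bound in \eqref{Phi}. Otherwise the common determinant is $O(N\delta)$, while one of the two matrices has length at least $P^{-O(1)}$. Both weights are then at most $P^{O(1)}\delta$, by the first bound in \eqref{Phi}. The exponents $O(1)$ here do not depend on $C'$, so the lemma follows for large $C'$.
\end{proof}

\subsection{The translates of $\chi$ are nearly independent}
We write $\mathbb E$ for the mean over $t\in\PP^1(\Z/N\Z)$.

\begin{lemma}\label{lem:char}
Let $1\le r\ll\log\log N$, and let $\ell_1,\dots,\ell_{2r}$ be divisors of $P$, one of which occurs only once. Then
\[
\Bigl|\mathbb E\prod_{i\le r}\chi(\gamma_{\ell_i}t)\prod_{i>r}\bar\chi(\gamma_{\ell_i}t)\Bigr|\le N^{-1/(30r)}.
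\]
\end{lemma}

\begin{proof}
We may suppose that $\ell_1$ occurs once. Let $A_i,B_i$ be the linear forms given by the rows of $\gamma_{\ell_i}$. In the coordinate $(t-1)/(t+1)$ their zeros are $-\ell_i$ and $\ell_i$. We are summing $\chi$ at the rational function $\prod(A_i/B_i)^{\pm1}$, over the $t$ where all $A_iB_i$ are units. Its logarithmic derivative is
\[
\sum_i\pm\frac{\ell_i}{A_iB_i}=\frac{G}{\prod_iA_iB_i}.
\]
The polynomial $G\in\Z[t]$ has degree at most $4r$ and coefficients $P^{O(r)}$. It is non-zero, because the zero of $A_1$ is not shared by any other factor. Let $D$ be the content of $G$ times $2\prod_{i>1}|\ell_1^2-\ell_i^2|$. Then $1\le D\le P^{O(r)}=N^{o(1)}$.

The mean is a product over $p^c\|N$ of local means, each of modulus at most one. If $c=1$ and $p\nmid D$, the rational function has a simple zero or pole modulo $p$. By Weil's bound the local mean is then at most $9rp^{-1/2}$.

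Let $c\ge2$, and shift $t$ by multiples of $p^{\lceil c/2\rceil}$ in either affine chart. As $\chi_p$ is primitive, only the $t$ with $p^{\lfloor c/2\rfloor}\mid G(t)$ contribute. Suppose $c':=\lfloor c/2\rfloor-v_p(D)>0$, and factor the primitive part of $G$ into primitive linear factors over $\overline{\Q}_p$. One factor must have valuation at least $c'/4r$ at $t$. This confines $t$ to at most $4r$ classes modulo $p^{\lceil c'/4r\rceil}$. So the local mean is at most $8rp^{-\lceil c'/4r\rceil}$.

In all cases the local mean is at most $p^{v_p(D)/8r-c/24r}$ if $p\ge(9r)^4$, and at most $9r$ times this otherwise. The product is at most $(9r)^{(9r)^4}D^{1/8r}N^{-1/24r}$, which suffices.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:low}}
Take $r:=\lceil8C\log\log N\rceil$. At most $r^{2r}2^{kr}$ tuples $(\ell_1,\dots,\ell_{2r})$ have every entry repeated. So Lemma~\ref{lem:char} gives, for any $|x_\ell|\le1$,
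\[
\mathbb E\Bigl|2^{-k}\sum_{\ell\mid P}x_\ell\chi(\gamma_\ell t)\Bigr|^{2r}\le r^{2r}2^{-kr}+N^{-1/(30r)}.
\]
Since each $\gamma_\ell$ is a permutation,
\[
\mathbb E\,\chi(t)F(t)=\mathbb E\;2^{-k}\sum_{\ell\mid P}F(\gamma_\ell t)\chi(\gamma_\ell t).
\]
By Lemma~\ref{lem:pattern}, the vector $(F(\gamma_\ell t))_\ell$ is within $1/P$ of one of at most $P^C$ fixed vectors with entries $L^{O(1)}$. Apply H\"older's inequality, and bound the maximum over these vectors by the sum. This gives
\[
|\mathbb E\,\chi(t)F(t)|\le P^{-1}+L^{O(1)}P^{C/2r}\bigl(r2^{-k/2}+N^{-1/(60r^2)}\bigr).
\]
Here $P^{C/2r}\le e^{k/8}$ and $N^{-1/(60r^2)}\le e^{-k}$, so the right side is $O(e^{-k/5})$. The proposition follows, because $\#\PP^1(\Z/N\Z)\preceq N$ and $L=e^{o(k)}$. \qed

\section{Lattices with a short vector}\label{sec:high}

\subsection{Traceless matrices}
For $g\mid N$ put
\[
\Lambda_g:=\{v\in R:\tr v=0,\ g\mid a(v)\},\qquad\text{and let}\quad g(v):=(a(v),N).
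\]
On $\Lambda_1$ the form $B$ has determinant $\pm2N^2$, and
\begin{equation}\label{rankone}
B(u,w)\equiv-2a(u)a(w)\pmod N .
\end{equation}
The lattice $\Lambda_g$ has covolume $\asymp g/\sqrt N$. Its dual under $B/N$ contains $\Lambda_{N/g}$ with index two.

\begin{lemma}\label{lem:sub}
If $\Lambda\subset\Lambda_1$ is a subgroup with $B(\Lambda,\Lambda)\subset h\Z$, then $\#\Lambda(1)\preceq1+\sqrt{N/h}$.
\end{lemma}

\begin{proof}
It suffices to show that each sublattice of rank $r\ge1$ has covolume at least $Z^{-3}\min(1,\sqrt{h/N})$. Choose a basis such that $a(\cdot)$ vanishes on all vectors but the first. By \eqref{rankone}, the Gram determinant of $B$ is divisible by $hN^{r-1}$. If it is non-zero, the covolume is at least $\sqrt{h/N}$.

Otherwise the sublattice is $\Z v$ or $\Z v+\Z v'$, with $v$ nilpotent and orthogonal to $v'$. In the second case $B(v'+xv,v'+xv)=B(v',v')\ne0$ for all real $x$. So $v'$ is at distance at least $\sqrt{h/N}$ from $\R v$. Now apply \eqref{nil}.
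\end{proof}

In particular, using \eqref{rankin},
\begin{equation}\label{ng}
\#\Lambda_g(1)\preceq\sqrt{N/g},\qquad\sum_{v\in\Lambda_1(1)}g(v)^{1/4}\preceq\sqrt N .
\end{equation}
The radius $1$ may be replaced by any constant. In the next two proofs we take a reduced basis $e_1,e_2,e_3$, in order of increasing length. We enlarge the unit ball to a box $|x_i|\le s_i$ with $s_i\asymp1/\|e_i\|$, which has a comparable number of points.

\begin{lemma}\label{lem:div}
For fixed $j\ge1$ we have $\sum\tau(|B(u,w)|)^j\preceq N$, where the sum is over $u,w\in\Lambda_1(1)$ with $B(u,w)\ne0$.
\end{lemma}

\begin{proof}
We have $s_1\gg N^{1/6}$, so $B(e_1,e_1)\ne0$ by \eqref{nil}. Write $u=xe_1+u'$ and $w=ye_1+w'$, with $u',w'\in\Z e_2+\Z e_3$. Let $K$ be the content of $B(u,w)$ as a polynomial in $x,y$. The polynomial $B(u,w)/K$ is primitive and of degree one in each variable. So it has at most $\delta\tau(\delta)$ zeros modulo any $\delta$.

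Landreau's inequality \cite{La} states that $\tau(n)^j\ll_j\sum_{\delta\mid n,\ \delta\le n^{1/7}}\tau(\delta)^{7j}$. Since $B(u,w)\ll N$, it shows that the mean of $\tau(|B(u,w)|)^j$ over $x,y$ is $\preceq\tau(K)^j$. It remains to prove $\sum_{u,w}\tau(K)^j\preceq N$.

There are $\preceq s_1\sqrt N$ pairs with $u'=0$ or $w'=0$. For them we use $K\le|B(e_1,e_1)|\ll N/s_1^2$, which gives $\tau(K)^j\ll\sqrt N/s_1$.

For the other pairs let $c(u'),c(w')$ be the greatest common divisors of the coordinates. Extend $e_1,u'/c(u')$ and $e_1,w'/c(w')$ to two bases of $\Lambda_1$. The determinant of the matrix of $B$ between them is divisible by the content of any $2\times2$ block. So $K\mid2N^2c(u')c(w')$. By \eqref{rankone} we also have $(K,N)\mid2g(u)g(w)$. Together these give $K\mid8c(u')c(w')g(u)^2g(w)^2$. The sum is therefore
\[
\ll\Bigl(\sum_{u'\ne0}\tau(c(u'))^jg(u)^{1/8}\Bigr)^2\le\sum_{u'\ne0}\tau(c(u'))^{2j}\sum_ug(u)^{1/4}\preceq N,
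\]
where all sums run over $u$ in the box. We used \eqref{ng} and the fact that $c(u')=c$ for a proportion $O(1/c)$ of the box.
\end{proof}

\begin{lemma}\label{lem:congr}
Let $g\mid N$ and $g^2\le N$. The number of $u,w\in\Lambda_g(1)$ with $g^2\mid B(u,w)$ is $\preceq Ng^{-22/21}$.
\end{lemma}

\begin{proof}
Put $S:=g^{1/20}$, and call $i$ long if $s_i\ge S$. Let $h$ be the greatest common divisor of $g^2$ and all $B(e_i,e_j)$ with $i,j$ long. If $h\ge g^{3/2}$, then Lemma~\ref{lem:sub} gives $\#\Lambda_g(1)\preceq S^3N^{1/2}g^{-3/4}$, which suffices.

Otherwise $h':=g^2/(g^2,B(e_i,e_j))\ge g^{1/12}$ for some long $i,j$, since $g^2/h$ is the least common multiple of at most six such numbers. Fix all coordinates except $x=u_i$ and $y=w_j$. For given $y$, the congruence confines $x$ to one class modulo $D=g^2/(g^2,B(e_i,e_j)y+c)$, where $c$ is a fixed integer. The $y$ with a given value of $D$ lie in one class to a modulus at least $h'/D$. So each $D\mid g^2$ accounts for a proportion $O(1/h'+1/S)$ of the pairs $(x,y)$. The total proportion is $O(g^{-1/21})$, and we conclude by \eqref{ng}.
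\end{proof}

For $h\mid N$ define $X_h$ by $\#\Lambda_h(1)\,\#\Lambda_{N/h}(1)=\sqrt N/X_h$.

\begin{lemma}\label{lem:few}
For fixed $\epsilon>0$ and all $X\ge1$, there are $\preceq X^\epsilon$ divisors $h$ with $X_h\le X$.
\end{lemma}

\begin{proof}
Exchanging $h$ and $N/h$, we may assume $\lambda_2(\Lambda_h)\gg1$. By duality,
\[
\sqrt N/X_h\asymp hN^{-1/2}\max\bigl(1,\lambda_1(\Lambda_h)^{-2}\bigr).
\]
So either $N/h\ll X$, or there is a non-zero $v_h\in\Lambda_h$ with $\|v_h\|^2\ll Xh/N$. If $v_h$ is isotropic, then $N/h\ll XZ^6$ by \eqref{nil}.

Among the anisotropic $v_h$ choose a maximal orthogonal family. It has at most three members, and every anisotropic $v_h$ has $B(v_h,v_{h'})\ne0$ for some member $v_{h'}$. This integer is divisible by $\lcm(h,h')$ and is $O(X\sqrt{hh'})$. Hence $h/h'$ is a quotient of two divisors of $N$ of size $O(X^2)$. Now use \eqref{rankin}.
\end{proof}

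\subsection{Counting short vectors}
\begin{lemma}\label{lem:short}
Let $1/H\le\mu\le L^{-1/2}$. The number of triples $(t,\alpha,\beta)$, with $t$ a unit and $0\ne(\alpha,\beta)\in\cL_t(\mu)$, is $\preceq N\mu^\nu$.

Moreover there is a set $\mathcal S_\mu$ of $\preceq1$ isometries of $(M_2(\Q),\det)$ such that all but $\preceq N\mu^{2\nu-2}$ of the triples have $\beta=\sigma\alpha$ for some $\sigma\in\mathcal S_\mu$. Each $\sigma$ preserves $R\otimes\Z_p$ for all but $O(\log N)$ primes $p$.
\end{lemma}

\begin{proof}
Integrality forces $\det\alpha=\det\beta$. Put $g:=(a(\alpha),d(\alpha),N)$, which is the same for $\beta$. Put $\alpha^0:=2\alpha-\tr\alpha$, $u:=\alpha^0-\beta^0$ and $w:=\alpha^0+\beta^0$. Then $u,w\in\Lambda_g(4\mu)$, both traces are multiples of $g$, and
\begin{equation}\label{factor}
2(\tr\alpha-\tr\beta)(\tr\alpha+\tr\beta)=-B(u,w).
\end{equation}
By \eqref{gap}, $\Lambda_g$ contains $\nu-1$ independent vectors of length $O(gL^{-A})$. So \eqref{ng} gives
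\begin{equation}\label{shrink}
\#\Lambda_g(4\mu)\preceq\mu^{\nu-1}\sqrt{N/g}\qquad\text{for }g\le\mu^{-1000}.
\end{equation}
We distinguish three cases.

(i) \emph{$\tr\alpha\ne\pm\tr\beta$.} Then $g^2\mid B(u,w)\ne0$, so $g^2\le N$. Let $P_g$ be the number of such pairs $(u,w)$. By \eqref{factor}, each gives $O(g\tau(|B(u,w)|))$ triples. By H\"older's inequality and Lemma~\ref{lem:div}, the total for a given $g$ is $\preceq gP_g^{1-\epsilon}N^\epsilon$ for any fixed $\epsilon>0$.

For $g\le\mu^{-1000}$ this is $\preceq N\mu^{2\nu-2}$ by \eqref{shrink}. For larger $g$ it is $\preceq Ng^{-1/25}\le N\mu^{20}g^{-1/50}$ by Lemma~\ref{lem:congr}. By \eqref{rankin}, this case gives $\preceq N\mu^{2\nu-2}$ triples.

(ii) \emph{$\tr\alpha=\tr\beta=0$.} Since $R^\sharp(2\mu)=\{0\}$, the pair $(t,\alpha)$ determines $\beta$, and $\alpha\ne0$. Put $h:=N/g$. Then $h\alpha\in R^\sharp$. If $h\le L^A$, then \eqref{gap} puts $\alpha$ in $U\cap E$, contradicting \eqref{nil}. So $h>L^A$. By \eqref{cong} we have $t^2\equiv1\pmod h$, which leaves $O(g\tau(h))$ values of $t$. By \eqref{ng} and \eqref{rankin}, the number of triples is
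\[
\preceq N\sum_{h\mid N,\ h>L^A}\tau(h)h^{-1/2}\preceq N\mu^6 .
\]

(iii) \emph{$\tr\alpha=\pm\tr\beta\ne0$.} We have $g\mid(\tr\alpha,g(\alpha^0))$. Summing over the trace, we see that each pair $(u,w)$ gives $O(\mu\sqrt N\,\tau(g(\alpha^0)))$ triples. Also $\det\alpha^0=\det\beta^0$, so $N\mid a(u)a(w)$. Thus $(u,w)\in\Lambda_h(4\mu)\times\Lambda_{N/h}(4\mu)$ for some $h\mid N$.

The determinant is divisible by $N$ on $\Lambda_h\cap\Lambda_{N/h}$, so by \eqref{nil} this lattice has no non-zero vector of length at most $8\mu$. Hence for fixed $h$, the matrix $\alpha^0=(u+w)/2$ determines $(u,w)$. By \eqref{shrink} and the definition of $X_h$, there are $\preceq\sqrt N\min(\mu^{\nu-1},1/X_h)$ pairs. By H\"older's inequality and \eqref{ng}, they give
\[
\preceq N\mu\,\min(\mu^{\nu-1},1/X_h)^{1-\epsilon}
\]
triples. By Lemma~\ref{lem:few}, the $h$ with $X_h>\mu^{-10}$ contribute $\preceq N\mu^6$ in total. There are $\preceq1$ other values of $h$, and they contribute $\preceq N\mu^\nu$.

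Fix one of these last values. By integrality, $\Lambda_h(4\mu)$ and $\Lambda_{N/h}(4\mu)$ are orthogonal. So one of them is zero or spans a line $\Q v$, where $v\in\Lambda_1(4\mu)$ and $0<|\det v|\le N$ by \eqref{nil}. Therefore $\beta^0=\pm\alpha^0$ or $\beta^0=\pm r_v\alpha^0$, where $r_v$ is the reflection in $v$. Together with the signs on the scalars, these maps form $\mathcal S_\mu$. They are integral at the primes not dividing $\det v$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:high}}
Consider the four scales $\mu=L^{-100\cdot16^i}$ with $0\le i\le3$. The exceptional primes are those where some element of one of the four sets $\mathcal S_\mu$ is not integral. We call a pair a \emph{solution} if it contributes a non-zero term to $S_t(m,m')$. By \eqref{Phi} it is enough to count solutions.

Let $t$ be high, and let $\lambda_i$ be the minima of $\cL_t$. We have $\lambda_5\gg1$, and the four intervals $(\mu^2,\mu^{1/8})$ are disjoint and lie above $\lambda_1$. So we can choose a scale $\mu$ and $1\le\kappa\le4$ with
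\[
\lambda_\kappa\le\mu^2,\qquad\lambda_{\kappa+1}\ge\mu^{1/8}.
\]
We treat each choice of $(\mu,\kappa)$ separately. Let $I$ be the rational span of $\cL_t(\mu)$, let $\mathcal I:=I\cap\cL_t$, and let $w_t:=(\lambda_1\cdots\lambda_\kappa)^{-1}$.

The space $I$ is isotropic of dimension $\kappa$, and $I\subset E\oplus E$ by \eqref{gap}. Every solution lies in $I^\perp$, since its pairing with a vector of $\cL_t(\mu)$ lies in $(mm')^{-1}\Z$ and is at most $2\rho\mu$. The set $\cL_t(\mu)$ has $\asymp\mu^\kappa w_t$ non-zero points. A proper subspace of $I$ contains a proportion $O(\mu)$ of them.

The number of solutions is at most $\#\cL_t(2mm'\rho)\preceq L^{32}\mu^{-3/8}w_t$. So any set of $t$ with $\sum w_t\preceq N\mu$ contributes $\preceq N$ and may be discarded. By Lemma~\ref{lem:short} we have $\sum_tw_t\preceq N\mu^{\nu-\kappa}$. We may therefore assume $\kappa\ge\nu$, and then $\sum_tw_t\preceq N$.

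The same lemma gives $\sum w_t\preceq N\mu^{2\nu-2-\kappa}$ over the $t$ such that $I$ lies in the graph of no $\sigma\in\mathcal S_\mu$. We discard these if $\kappa<2\nu-2$. For discarded $t$ we reset $w_t:=0$. Three cases remain, and we put $n_t:=1$ except in the last.

We shall use two elementary facts. First, for $M\le4L^2$, a coset of $M^{-1}\mathcal I$ splits into $M^{2\kappa}$ classes modulo $M\mathcal I$. Each class has $\preceq M^{-\kappa}w_t$ points of length at most $2\rho$. Second, let $p$ be odd, and consider a quadratic polynomial over $\Z_p$ whose quadratic part has rank at least two modulo $p$. It vanishes on a proportion at most $(i+1)p^{-i}$ of the classes modulo $p^i$, as one sees by completing the square on a unimodular plane.

\smallskip
(i) \emph{$\nu=3$ and $\kappa=4$.} Then $U\oplus U\subset I^\perp=I\subset E\oplus E$. So $U$ is isotropic and $E$ consists of triangular matrices. There are no solutions.

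\smallskip
(ii) \emph{$\nu\ge3$ and $I=\{(x,\sigma x):x\in E\}$ with $\sigma\in\mathcal S_\mu$.} A solution satisfies $\sigma^{-1}\beta-\alpha\in U$. If $\nu=4$, then $\beta=\sigma\alpha$. If $\nu=3$, write $U=\Q v$ with $v\in R^\sharp(Y)$, and $\sigma^{-1}\beta=\alpha+xv$. Equality of determinants gives $xB(\alpha,v)+x^2\det v=0$. Since $\alpha$ is not triangular, either $\beta=\sigma\alpha$, or $\det v\ne0$ and $\beta=\sigma r_v\alpha$. These two isometries agree on $E$. Both are integral at the primes dividing $mm'$, because $\det v/N$ is an integer of size at most $Y^2<L$.

Hence every solution lies in $M^{-1}\cL_t$, where $M:=(m,m')$. The class of $\alpha$ modulo $E$ takes $\preceq M^{4-\nu}$ values, since for $\nu=3$ it is determined by $B(\alpha,v)/N\in M^{-1}\Z$. Given this class and the isometry, the solutions lie in one coset of $M^{-1}\mathcal I$.

At $p\mid M$ the first projection identifies $\mathcal I\otimes\Z_p$ with $(E\cap R)\otimes\Z_p$, on which $\det$ has rank at least two modulo $p$. So the condition $\det\alpha\in\Z$ holds on a proportion $O(M^{-2})$ of the classes modulo $M\mathcal I$. The number of solutions is therefore
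\[
\preceq M^{4-\nu}\cdot M^{\nu-2}w_t=M^2w_t ,
\]
as required both for $m=m'$ and for coprime $m,m'$.

\smallskip
(iii) \emph{$\nu=2$.} Since $E$ is non-degenerate, $\kappa=2$ and $I$ is maximal isotropic in $E\oplus E$. We first show that $I$ is the graph of an isometry $\sigma$ of $E$. If not, then $I=\Q x\oplus\Q x'$ with $x,x'\in E$ isotropic, and hence of non-zero trace. If $(x,0)\in\cL_t$, then $x\in R^\sharp$, so $N\mid\tr x$ and $\|x\|\gg\sqrt N$. Since $\lambda_1(R)\gg N^{-1/2}$, the covolume of $\mathcal I$ would be $\gg1$. This is false.

Thus $\sigma x=\gamma x$ or $\sigma x=\gamma\bar x$, for some $\gamma\in E$ of norm one. Choose $(x,\sigma x)\in\cL_t(\mu)$ with $\det x\ne0$, and put $n_t:=|\det x|\le N$.

Write a solution as $\alpha=x+y$, $\beta=x'+y'$, with $x,x'\in E$ and $y,y'\in U$. Then $(x,x')\in I$, and so $\det y=\det y'$. Let $D$ be the determinant of $B/N$ on $U\cap R^\sharp$, so that $0<|D|\ll Y^4$. In a reduced basis of this lattice, the coordinates of $y$ lie in $(Dm)^{-1}\Z$ and are $\preceq1$. Hence
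\begin{equation}\label{dety}
\det y/N\in(Dm)^{-2}\Z,\qquad\det y/N\preceq1 .
\end{equation}
If $\det y=0$, then $y=0$, since $\alpha$ is not triangular. By the divisor bound for binary quadratic forms, each value of $\det y$ therefore comes from $\preceq1$ vectors $y$. The same holds for $y'$.

Let $p\mid mm'$. Since $p\nmid DN$, the lattice $R\otimes\Z_p$ is the orthogonal sum of its parts in $E$ and $U$. So $\mathcal O:=(E\cap R)\otimes\Z_p$ is the maximal order of an unramified quadratic algebra. If $p$ is inert, then $\gamma$ is a unit and we put $j:=0$. If $p$ splits, let $\pm j$ be the two valuations of $\gamma$, with $j\ge0$. The first projection of $\mathcal I\otimes\Z_p$ is $\mathcal O\cap\sigma^{-1}\mathcal O$. This is a principal ideal of norm $p^j$, and so $p^j\mid n_t$.

Suppose $(m,m')=1$. Then $\det y=\det y'$ is integral at the primes dividing $m$. By \eqref{dety} there are $\preceq1$ pairs $(y,y')$. For each, the solutions lie in one coset of $I\cap\cL_t^{m,m'}$. At $p\mid m$, the index of $\mathcal I$ in this lattice is
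\[
[m^{-1}\mathcal O\cap\sigma^{-1}\mathcal O:\mathcal O\cap\sigma^{-1}\mathcal O]=(m,p^j),
\]
and similarly at $p\mid m'$. So there are $\preceq(m,n_t)(m',n_t)w_t$ solutions.

Finally suppose $m=m'>1$, and put $Q:=(m^2,p^j)$. Then $\det x\in Qm^{-2}\Z_p$. Since $\det\alpha\in\Z$, the same holds for $\det y$. By \eqref{dety} there are $\preceq m^2/Q$ pairs $(y,y')$. For each, the solutions lie in one coset of $m^{-1}\mathcal I$. On this coset, $\det\alpha\in\Z_p$ is a congruence modulo $m^2/Q$ for a binary form unimodular at $p$. It holds on a proportion $O(Q/m^2)$ of the classes modulo $m\mathcal I$, which leaves $\preceq Qw_t$ points. So there are $\preceq m^2w_t$ solutions.

Summing over $t$ completes the proof. \qed

\section{Proof of the other results}\label{sec:other}

\subsection{Proof of Proposition~\ref{prop:dist} and Corollary~\ref{cor:const}}
Let $\omega_f$ be the harmonic weights. The Petersson formula gives
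\[
\sum_{f\in S_2^*(N,\chi)}\omega_fa_n=\delta_{n,1}+O\Bigl(\sqrt n\sum_{N\mid c}c^{-2}|S_\chi(1,n;c)|\Bigr).
\]
Write $c=Nc_1c_2$ with $c_1\mid N^\infty$ and $(c_2,N)=1$. The trivial bound modulo $Nc_1$ and Weil's bound modulo $c_2$ give $|S_\chi(1,n;c)|\le Nc_1\tau(c_2)\sqrt{c_2}$. So the error is $O_n(N^{-1}\log\log N)$.

Take $n=2^i3^j$ and $x_p:=\chi(p)^{-1/2}a_p\in[-2,2]$. The mean of $U_i(x_2)U_j(x_3)$ then tends to zero unless $i=j=0$. Hence $(x_2,x_3)$ converges in law to a pair of independent Sato--Tate variables. The function $h$ is continuous and $h_f=h(x_2,x_3)$. Proposition~\ref{prop:dist} now follows from Theorem~\ref{th:main}.

Put $s:=N/q^2$. By Theorem~\ref{th:main},
\[
2\pi e\,N^{-1/4}\|f\|_\infty=s^{-1/4}h_f+o(1).
\]
So all accumulation points lie in the stated intervals. Conversely, let $s$ be $1$ or a prime at least $5$, and take $N=sp^2$ with $p\to\infty$. Such moduli have even primitive characters. The function $h$ takes every value in $[1,\sqrt3]$. By Proposition~\ref{prop:dist}, every point of $s^{-1/4}[1,\sqrt3]$ is therefore an accumulation point. Consecutive values of $s$ have ratio less than $9$, so these intervals cover $(0,\sqrt3]$. The set of accumulation points is closed, and the corollary follows. \qed

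\subsection{Proof of Proposition~\ref{prop:point}}
We have $b\mid96$, since $\tau(p^j)\le p^{j/2}$ for all prime powers not dividing $96$. Also $(b,N)=1$, since $|a_p|=1$ for $p\mid N$. The map $x\mapsto\chi(1+xq)$ is a primitive additive character modulo $q$. So $a$ exists and is prime to $q$.

The cusp $\fa=a/q$ has $w_\fa=1$, $q_\fa=q$ and $1+v_\fa=\mat{1-aq}{a^2}{-q^2}{1+aq}$. Comparing $x=0$ and $x=1$ in Lemma~\ref{lem:wh} gives $b_\fa=b$. At the stated point $y_\fa(z)=q/(2\pi b)$. So the main term of \eqref{oneterm} is $(2\pi e)^{-1}h_fq^{1/2}$, and Theorem~\ref{th:main} concludes the proof. \qed

\end{document}
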